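\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\abs}[1]{\left\lvert {#1} \right\rvert}
\newcommand{\norm}[1]{\left\lVert {#1} \right\rVert}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\D}{{\mathbb{D}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Julia sets of H\'enon maps and real hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The polynomial automorphisms of $\C^2$ of positive entropy whose small Julia
set lies locally in a real hypersurface of class $C^1$ are classified. They
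are conjugate to real automorphisms whose small Julia set lies in $\R^2$. It
is enough that the measure of maximal entropy give mass to such a
hypersurface, or that one slice of a Green current give mass to a $C^1$ curve.
No hyperbolicity and no condition on the Jacobian is assumed. As a consequence,
the real-analytic closure of every piece of the small Julia set is determined.
An example shows that $C^1$ cannot be replaced by rectifiable.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when the Julia set of a polynomial automorphism of
$\C^2$ lies, even locally, in a real hypersurface. In one variable the
corresponding question goes back to Fatou \cite{Fatou}. If a relatively open
piece of the Julia set of a rational map lies in a smooth curve, then the whole
Julia set lies in a circle; see Eremenko and van Strien \cite{EvS}. We prove
that in two variables the real plane takes the place of the circle.

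Our references for the general theory are \cite{BS1}, \cite{BLS} and
\cite{HO}, and we begin by recalling the notation. A \emph{H\'enon map} is a
composition
\begin{equation*}
f = h_m \circ \cdots \circ h_1 , \qquad
h_j(x,y) = \bigl(y,\, p_j(y) - a_j x\bigr) ,
\end{equation*}
where $a_j \in \C\setminus\{0\}$ and $p_j$ is a polynomial of degree
$d_j \geq 2$. Its degree is $d = d_1 \cdots d_m$. By Friedland and Milnor
\cite{FM}, every polynomial automorphism of $\C^2$ of positive entropy is
polynomially conjugate to a H\'enon map. The \emph{Green functions} of $f$ are
\begin{equation*}
G^\pm = \lim_{n \to \infty} d^{-n} \log^+ \norm{f^{\pm n}} .
\end{equation*}
They vanish exactly on the sets $K^\pm$ of points with bounded forward,
respectively backward, orbit. We write $K = K^+ \cap K^-$. The
\emph{Green currents} $T^\pm = dd^c G^\pm$ have as supports the
\emph{Julia sets} $J^\pm = \partial K^\pm$. Here $dd^c$ is normalized so that
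$dd^c \log\abs{t}$ is the Dirac mass in $\C$. The measure
$\mu = T^+ \wedge T^-$ is the unique measure of maximal entropy, and its
support $J^*$ is the \emph{small Julia set}.

If $\delta \colon \D \to \C^2$ is a holomorphic disc, we call
$dd^c (G^+ \circ \delta)$ a \emph{slice measure} of $T^+$. Its support is the
boundary of $\delta^{-1}(K^+)$ in $\D$, and is called a \emph{slice} of $J^+$.
Curves and hypersurfaces of class $C^1$ are embedded real submanifolds, not
necessarily closed. A measure \emph{charges} a set if it gives the set
positive mass.

Bedford and Kim proved that $J^+$ is never a $C^1$ manifold \cite{BK1} and is
never semianalytic \cite{BK2}. Cantat and Dujardin \cite{CD} proved that a
slice of $J^+$ is never a smooth curve, or even a rectifiable one. These
results concern a set that is \emph{equal} to a smooth object. Containment is a
different matter, because there are examples. If $f$ has real coefficients,
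then by Bedford, Lyubich and Smillie \cite[\S 10]{BLS} the conditions
\begin{equation*}
J^* \subset \R^2 , \qquad K \subset \R^2 , \qquad
h_{\mathrm{top}}(f|_{\R^2}) = \log d
\end{equation*}
are equivalent. They hold for real horseshoes, and also for some maps that are
not hyperbolic \cite{BS04}. For these maps the slice of $J^+$ by the unstable
manifold of a saddle point lies in a line. Maps with this last property are
studied in \cite{CD} under the name \emph{unstably linear}. To our knowledge it
has remained open whether there are any besides the real ones. Our main result
says that there are none, under a much weaker hypothesis.

\begin{thm} \label{mainthm}
For a H\'enon map $f$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\mu$ charges a real hypersurface of class $C^1$.
\item $\mu$ charges the zero set of a nonzero real-analytic function on a ball.
\item Some slice measure of $T^+$ charges a curve of class $C^1$.
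\item After a change of coordinates
$(x,y) \mapsto (\alpha x + \beta, \alpha' y + \beta')$, the map $f$ has real
coefficients and $J^* \subset \R^2$.
\end{enumerate}
\end{thm}

When (iv) holds we say that $f$ \emph{has a real Julia set}, and we denote by
$\Pi$ the plane that corresponds to $\R^2$. Condition (iii) involves only one
of the two Green currents. It nevertheless forces the Jacobian of $f$ and all
the stable multipliers to be real. In terms of sets, we obtain the following
form of Fatou's theorem.

\begin{cor} \label{fatoucor}
Suppose that a nonempty relatively open subset of $J^*$, $J^+$ or $J^-$ is
contained in a real hypersurface of class $C^1$, or that a nonempty slice of
$J^+$ or $J^-$ is contained in a curve of class $C^1$. Then $f$ has a real
Julia set.
\end{cor}

We can also list all the real-analytic equations that a piece of $J^*$
satisfies. In particular, a real-analytic hypersurface, Levi-flat or not and
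possibly singular, is charged by $\mu$ only if it contains an open piece of
$\Pi$.

\begin{cor} \label{closurecor}
Let $\rho \not\equiv 0$ be a real-analytic function on a ball $B \subset \C^2$
that vanishes on a set of positive $\mu$-measure. Then $f$ has a real Julia set
and $\rho$ vanishes on $B \cap \Pi$.
\end{cor}

The proof has two parts. We first rescale a disc by the iterates of $f$ and
obtain an entire curve in $K^-$ along which $G^+$ is harmonic off the real
axis. Rescalings of this kind come from the theory of quasi-expansion of
Bedford and Smillie \cite{BS8}, and are also used in \cite{CD}. We then show
that along this curve the B\"ottcher function and its Schwarz reflection have
the same modulus, so that they agree up to a unimodular constant. The
B\"ottcher function differs from a coordinate by a bounded amount, and
Liouville's theorem turns the relation into a real linear equation. The model
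for this step is the classical treatment of symmetries of polynomial Julia
sets; see \cite{Beardon}.

In \S \ref{sec:slices} we deduce the results above from a statement about
slices, and reduce that statement to one about entire curves. In
\S \ref{sec:infinity} we recall the behaviour of $K^-$ at infinity. The entire
curves are studied in \S \ref{sec:curves}, which completes the proof. In
\S \ref{sec:ex} we work out the quadratic family.

\section{Slices of the Green current} \label{sec:slices}

The technical result behind Theorem \ref{mainthm} is the following.

\begin{thm} \label{slicethm}
Suppose that a slice measure of $T^+$ charges a curve of class $C^1$. Then
there are real affine lines $\ell_1, \ell_2 \subset \C$ such that
$J^* \subset \ell_1 \times \ell_2$.
\end{thm}

Let $\tau(x,y) = (y,x)$. Then $\tau \circ f^{-1} \circ \tau$ is again a H\'enon
map. Its forward Green function is $G^- \circ \tau$, and its small Julia set is
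$\tau(J^*)$. So the theorem holds for $T^-$ as well.

We will use the following known facts.

\begin{lemma} \label{facts}
Let $f$ be a H\'enon map.
\begin{enumerate}[(a)]
\item The functions $G^\pm$ are continuous and plurisubharmonic, they are
pluriharmonic where they are positive, and
$G^\pm \circ f = d^{\pm 1} G^\pm$. Moreover,
\begin{equation} \label{eq:proper}
\max (G^+,G^-) = \log^+ \norm{\cdot} + O(1) \quad \text{on } \C^2 .
\end{equation}
\item The measure $\mu$ charges no pluripolar set, and $J^*$ is the closure of
the set of saddle periodic points.
\item For $\mu$-almost every $z$ there are stable and unstable manifolds
through $z$. They are immersed complex curves with distinct tangent lines
$E^s(z)$ and $E^u(z)$. The conditional measures of $\mu$ along unstable
manifolds are normalized restrictions of the slice measures of $T^+$, and
likewise for stable manifolds and $T^-$.
\item If $G^+$ is not harmonic on an embedded holomorphic disc, then the stable
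manifold of every saddle periodic point meets this disc.
\end{enumerate}
\end{lemma}

For (a) see \cite{BS1}, and for (b) see \cite{BS3} and \cite[\S 9]{BLS}. Part
(c) is in \cite{BS3} and \cite[\S 3]{BLS}. For (d) see \cite[\S 9]{BLS} and
\cite[Lemma 5.1]{DL}.

\begin{proof}[Proof of Theorem \ref{mainthm}]
We start with an observation. Let $H$ be a $C^1$ hypersurface and suppose that
\begin{equation*}
A = \{ z \in H \mid E^u(z) \not\subset T_z H \}
\end{equation*}
has positive $\mu$-measure. By Lemma \ref{facts}(c), there is a disc in an
unstable manifold whose slice measure charges $A$. At points of $A$ this disc
is transverse to $H$. The points where it meets $H$ transversally form a $C^1$
curve, so (iii) holds.

Suppose (iii). By Theorem \ref{slicethm}, a change of coordinates of the stated
form gives $J^* \subset \R^2$. Let $\bar{f}$ be obtained by conjugating the
coefficients of $f$ in these coordinates. As $f(J^*) = J^*$, we have
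$f = \bar{f}$ on $J^*$. By Lemma \ref{facts}(b), $J^*$ lies in no algebraic
curve. Hence $f = \bar{f}$, which is (iv).

Suppose (iv). Then (ii) is clear. Furthermore, no complex line is parallel to
both of the hyperplanes $\{\Im x = 0\}$ and $\{\Im y = 0\}$. So the observation
applies to one of them and gives (iii).

Next, (ii) implies (i). Indeed, the zero set of a nonzero real-analytic
function $\rho$ on a ball is covered by the countably many sets
$\{ \partial^I \rho = 0 ,\ d(\partial^I \rho) \neq 0 \}$, where $I$ is a
multi-index, and each of these is a smooth hypersurface.

Finally, suppose that $\mu(H) > 0$ for a $C^1$ hypersurface $H$. The lines
$E^u(z)$ and $E^s(z)$ span $\C^2$, so they do not both lie in $T_z H$. The
observation therefore applies to $f$ or to $\tau \circ f^{-1} \circ \tau$. One
of these maps satisfies (iii), hence (iv), and then so does the other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fatoucor}]
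The statements about $J^*$ and about slices are immediate from Theorem
\ref{mainthm}. Suppose that $J^+ \cap B \subset H$, where $H$ is a $C^1$
hypersurface and $B$ is a ball centered at a point $z \in J^+$. Choose linear
coordinates such that neither coordinate axis is parallel to $T_z H$. After
shrinking $B$, every complex line parallel to an axis meets $H \cap B$
transversally. Since $z \in \supp T^+$, the function $G^+$ is not harmonic on
$B$. It therefore fails to be harmonic on the intersection of $B$ with one of
these lines. This gives a nonempty slice contained in a $C^1$ curve. The case
of $J^-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closurecor}]
By Theorem \ref{mainthm} we may assume that $J^* \subset \Pi = \R^2$. The
restriction of $\rho$ to the convex set $B \cap \R^2$ extends holomorphically
to a connected neighbourhood. The extension vanishes on a set of positive
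$\mu$-measure, so it vanishes identically by Lemma \ref{facts}(b).
\end{proof}

We now turn to Theorem \ref{slicethm}. Its proof is organized around the
following objects.

\begin{defn}
A \emph{flat curve} is a holomorphic map $\psi \colon \C \to \C^2$ with values
in $K^-$ such that $g = G^+ \circ \psi$ is nonconstant and harmonic on
$\C \setminus \R$.
\end{defn}

The function $g$ is nonnegative, continuous and subharmonic. If $\psi$ is a
flat curve, then so is $f^n \circ \psi$ for every $n \in \Z$, with $d^n g$ in
place of $g$. Theorem \ref{slicethm} follows from the next lemma together with
Proposition \ref{planeprop} below.

\begin{lemma} \label{rescale}
If a slice measure of $T^+$ charges a curve of class $C^1$, then a flat curve
exists.
\end{lemma}

\begin{proof}
Let $v = G^+ \circ \delta$ and $\nu = dd^c v$, and let $\gamma \subset \D$ be a
$C^1$ curve with $\nu(\gamma) > 0$. By the differentiation theorem for Radon
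measures \cite[Chapter 2]{Mattila}, $\nu$-almost every
$a \in \gamma \cap \supp \nu$ satisfies
\begin{equation} \label{eq:density}
\lim_{r \to 0} \frac{\nu(B(a,r) \setminus \gamma)}{\nu(B(a,r))} = 0 ,
\qquad
\liminf_{r \to 0} \frac{\nu(B(a,r))}{r^2} > 0 .
\end{equation}
Fix such a point. We have $v(a) = 0$, since $v$ is harmonic where it is
positive. Choose $r_0 > 0$ with $\overline{B(a,r_0)} \subset \D$, and let
$M(r)$ be the maximum of $v$ on $\overline{B(a,r)}$. Jensen's formula gives
\begin{equation} \label{eq:jensen}
\nu(B(a,r)) \log 2 \leq M(2r) .
\end{equation}
Hence $M(r)/r^3 \to \infty$ as $r \to 0$.

We choose the scales by the usual device of P\'olya peaks. For large $j$, let
$r_j$ be a point where $M(r)/r^3$ attains its maximum on $[1/j, r_0]$. Then
$r_j \to 0$, and
\begin{equation} \label{eq:peak}
M(R r_j) \leq R^3 M(r_j) \quad \text{for } 1 \leq R \leq r_0/r_j .
\end{equation}
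The numbers $M(r_j)$ are positive and tend to $0$. So there are integers
$n_j \to \infty$ with $1 \leq d^{n_j} M(r_j) < d$. Let $e$ be a unit tangent
vector of $\gamma$ at $a$, and put
\begin{equation*}
\psi_j(\zeta) = f^{n_j} \bigl( \delta(a + r_j e \zeta) \bigr) ,
\qquad \abs{\zeta} \leq r_0/r_j .
\end{equation*}
By \eqref{eq:peak} and Lemma \ref{facts}(a),
\begin{equation*}
G^+ \circ \psi_j(\zeta) \leq d \max(1,\abs{\zeta})^3 ,
\qquad
G^- \circ \psi_j = O(d^{-n_j}) .
\end{equation*}
By \eqref{eq:proper} the maps $\psi_j$ are locally uniformly bounded. A
subsequence converges to an entire map $\psi$ with values in $K^-$. The
function $g = G^+ \circ \psi$ vanishes at $0$ and has maximum at least $1$ on
the closed unit disc, so it is nonconstant.

Let $E \subset B(0,R) \setminus \R$ be compact, with $R \geq 1$. For large $j$
the set $a + r_j e E$ does not meet $\gamma$. By \eqref{eq:density},
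\eqref{eq:jensen} and \eqref{eq:peak}, the mass of $dd^c(G^+ \circ \psi_j)$ on
$E$ is at most
\begin{equation*}
d^{n_j} \nu \bigl( B(a,R r_j) \setminus \gamma \bigr)
= o \bigl( d^{n_j} M(2R r_j) \bigr) = o(1) .
\end{equation*}
These measures converge weakly to $dd^c g$. Therefore $g$ is harmonic on
$\C \setminus \R$.
\end{proof}

\section{Behaviour at infinity} \label{sec:infinity}

Far out in $K^-$, each coordinate is within bounded distance of a holomorphic
function whose modulus depends only on $G^+$. For the coordinate $y$ this is
the B\"ottcher function of Hubbard and Oberste-Vorth \cite{HO}. We repeat the
construction, since we need the error term and both coordinates.

\begin{lemma} \label{bottcher}
There is a constant $C > 0$ with the following property. Let $u$ be one of the
coordinates $x$, $y$. Then there is a holomorphic function $\varphi_u$ on a
neighbourhood of $K^- \cap \{ G^+ > C \}$ such that on this set
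\begin{equation*}
\abs{u - \varphi_u} \leq C , \qquad
\log \abs{\varphi_u} = \epsilon_u G^+ + \kappa_u .
\end{equation*}
Here $\epsilon_y = 1$, $\epsilon_x = 1/d_m$, and $\kappa_u$ is a constant.
\end{lemma}

\begin{proof}
Let $V^+ = \{ \abs{y} > \max(\abs{x},R) \}$ with $R$ large. On $V^+$ we have
\begin{equation} \label{eq:factor}
y \circ h_j = b_j y^{d_j} \bigl( 1 + O(1/\abs{y}) \bigr) ,
\end{equation}
where $b_j$ is the leading coefficient of $p_j$. In particular, each $h_j$ maps
$V^+$ into itself. It follows that on $V^+$,
\begin{equation*}
y \circ f = b y^d (1+\sigma) , \qquad
\sigma = O(1/\abs{y}) , \qquad \abs{y \circ f} \geq 2\abs{y} ,
\end{equation*}
with a constant $b \neq 0$, and $\abs{\sigma} < 1/2$ if $R$ is large. Using
principal branches, define
\begin{equation*}
\varphi_y = y \prod_{n \geq 0} (1 + \sigma \circ f^n)^{1/d^{n+1}} .
\end{equation*}
The product is $1 + O(1/\abs{y})$, so $\varphi_y - y$ is bounded on $V^+$. The
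definition of $G^+$ gives
$\log \abs{\varphi_y} = G^+ - (d-1)^{-1} \log \abs{b}$.

For large $R$, points with $\abs{x} \geq \abs{y}$ and $\abs{x} > R$ have
unbounded backward orbit. Thus $K^- \setminus V^+$ is bounded, and
$K^- \cap \{ G^+ > C \} \subset V^+$ for large $C$. This settles the case
$u = y$.

For $u = x$, consider the H\'enon map
$\tilde{f} = h_m^{-1} \circ f \circ h_m$, and mark the objects attached to it
with a tilde. We have $h_m(\tilde{K}^\pm) = K^\pm$. Every point outside
$\tilde{K}^+$ eventually enters $V^+$ under $\tilde{f}$. So \eqref{eq:factor}
and the identity $f^n \circ h_m = h_m \circ \tilde{f}^n$ give
$G^+ \circ h_m = d_m \tilde{G}^+$. Since $y \circ h_m^{-1} = x$, we may take
$\varphi_x = \tilde{\varphi}_y \circ h_m^{-1}$, after increasing $C$.
\end{proof}

\section{Flat curves} \label{sec:curves}

The main result of this section is the following.

\begin{prop} \label{planeprop}
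If a flat curve exists, then there are real affine lines
$\ell_1, \ell_2 \subset \C$ such that $J^* \subset \ell_1 \times \ell_2$.
\end{prop}

We first collect what potential theory says about the function $g$. Write
$\zeta = \xi + i\eta$. In a formula containing $c_\pm$, the sign is that of
$\eta$.

\begin{lemma} \label{poisson}
Let $g \geq 0$ be continuous and subharmonic on $\C$, and harmonic on
$\C \setminus \R$. Then there are constants $c_\pm \geq 0$ such that for
$\eta \neq 0$,
\begin{equation*}
g(\zeta) = c_\pm \abs{\eta} + P(\zeta) , \qquad
P(\zeta) = \frac{1}{\pi} \int_\R \frac{\abs{\eta}\, g(t)}{(\xi-t)^2+\eta^2}\,dt .
\end{equation*}
For each $\zeta \notin \R$ we have $P(r\zeta) = o(r)$ as $r \to \infty$.
Furthermore, with an absolute constant $C_0$,
\begin{equation} \label{eq:max}
\max_{\abs{\zeta} \leq r} g(\zeta) \leq C_0 \bigl( g(ir) + g(-ir) \bigr) .
\end{equation}
\end{lemma}

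\begin{proof}
The first formula is the Herglotz representation in the two half-planes. The
boundary measure is $g(t)\,dt$ in both, because $g$ is continuous. The second
assertion follows by dominated convergence.

For $0 < \abs{\eta} \leq 2r$, treating $\abs{t} \leq 4r$ and $\abs{t} > 4r$
separately, we find
\begin{equation*}
\int_{-2r}^{2r} \frac{\abs{\eta}}{(\xi-t)^2+\eta^2}\,d\xi
\leq \frac{17\pi\, r^2}{r^2+t^2} .
\end{equation*}
Hence the integral of $g$ over the square $[-2r,2r]^2$ is at most an absolute
constant times $r^2 ( g(ir)+g(-ir) )$. The sub-mean value inequality on discs
of radius $r$ now gives \eqref{eq:max}.
\end{proof}

The next lemma will remove the linear terms. It is a form of the theorem of
Cantat and Dujardin \cite{CD} that a slice is not a smooth curve, and we give a
direct proof.

\begin{lemma} \label{nolinear}
There is no flat curve with $g(\zeta) = c_\pm \abs{\eta}$.
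\end{lemma}

\begin{proof}
Suppose that $\psi$ is such a curve. Replacing $\zeta$ by $-\zeta$ if
necessary, we may assume that $c_+ > 0$. Let $u$ be $x$ or $y$, and let $C$ be
as in Lemma \ref{bottcher}. On the half-plane $\eta > C/c_+$, the holomorphic
function $\varphi_u \circ \psi$ has modulus
$\exp(\epsilon_u c_+ \eta + \kappa_u)$. It therefore equals
$\alpha e^{-i \epsilon_u c_+ \zeta}$ for a constant $\alpha \neq 0$. If
$c_- > 0$, then in the same way it equals $\beta e^{i \epsilon_u c_- \zeta}$ on
the half-plane $\eta < -C/c_-$. If $c_- = 0$, put $\beta = 0$.

Consider the entire function
\begin{equation} \label{eq:trig}
u \circ \psi(\zeta) - \alpha e^{-i \epsilon_u c_+ \zeta}
- \beta e^{i \epsilon_u c_- \zeta} .
\end{equation}
It is bounded on $\{ g > C \}$ by Lemma \ref{bottcher}. On $\{ g \leq C \}$
each of its three terms is bounded, the first one by \eqref{eq:proper}. So it
is constant.

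Thus both components of $\psi$ are finite sums of exponentials $e^{i s \zeta}$
with $s \in \R$. Let $\Gamma \subset \R$ be the group generated by the
frequencies $s$ that occur. For every polynomial $Q$ on $\C^2$, all frequencies
of $Q \circ \psi$ lie in $\Gamma$.

Now apply \eqref{eq:trig} with $u = y$ to the flat curve $f^{-n} \circ \psi$,
whose constants are $d^{-n} c_\pm$. We see that
$(y \circ f^{-n}) \circ \psi$ has the frequency $-d^{-n} c_+$. Since
$y \circ f^{-n}$ is a polynomial, $\Gamma$ contains $c_+ \Z[1/d]$. This is
impossible, because $\Gamma$ is a finitely generated abelian group and
$\Z[1/d]$ is not finitely generated.
\end{proof}

\begin{lemma} \label{symmetric}
Let $\psi$ be a flat curve and $g = G^+ \circ \psi$. Then
$g(\bar{\zeta}) = g(\zeta)$, and $g > 0$ on $\C \setminus \R$. Moreover,
$g(\zeta) = o(\abs{\zeta})$ as $\zeta \to \infty$, and $g(ir) \to \infty$ as
$r \to \infty$.
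\end{lemma}

\begin{proof}
Put $\psi_n(\zeta) = f^{-n}(\psi(d^n \zeta))$. These maps take values in $K^-$,
and
\begin{equation*}
G^+ \circ \psi_n(\zeta) = d^{-n} g(d^n \zeta) .
\end{equation*}
By Lemma \ref{poisson}, the right side is locally uniformly bounded and
converges to $c_\pm \abs{\eta}$ off the real axis. By \eqref{eq:proper}, a
subsequence of $\psi_n$ converges to an entire map $\psi_\infty$ with values in
$K^-$. By continuity, $G^+ \circ \psi_\infty = c_\pm \abs{\eta}$ on $\C$. Lemma
\ref{nolinear} forces $c_+ = c_- = 0$.

So $g = P$ off the real axis. This function is symmetric, and it is positive
because $g \not\equiv 0$. The inequality \eqref{eq:max} now reads
\begin{equation*}
\max_{\abs{\zeta} \leq r} g(\zeta) \leq 2 C_0\, g(ir) = o(r) .
\end{equation*}
The left side tends to infinity, since a nonconstant subharmonic function on
$\C$ is unbounded above. Both remaining assertions follow.
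\end{proof}

We can now compare the B\"ottcher functions with their reflections.

\begin{lemma} \label{lines}
If $\psi$ is a flat curve, then $\psi(\R)$ is contained in a product of two
real affine lines.
\end{lemma}

\begin{proof}
For a holomorphic function $F$, write
$F^*(\zeta) = \overline{F(\bar{\zeta})}$. Let $u$ be $x$ or $y$, and put
$F = u \circ \psi$ and $\Phi = \varphi_u \circ \psi$. The function $F$ is
entire, and $\Phi$ is holomorphic on $\Omega = \{ g > C \}$.

By Lemma \ref{symmetric}, $\Omega$ is symmetric about the real axis and
contains a ray $\{ ir \mid r \geq r_1 \}$. On $\Omega$ we have
\begin{equation*}
\abs{\Phi} = \exp(\epsilon_u g + \kappa_u) = \abs{\Phi^*} .
\end{equation*}
So there is a constant $\alpha$ with $\abs{\alpha} = 1$ such that
$\Phi = \alpha \Phi^*$ on the component of $\Omega$ that contains the ray.

Consider the entire function $L = F - \alpha F^*$. By Lemma \ref{bottcher},
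$\abs{L} \leq 2C$ on the ray. Since $L^* = -\bar{\alpha} L$, the same bound
holds on the conjugate ray. Hence $L$ is bounded on the imaginary axis. On the
other hand, $\psi$ takes values in $K^-$, so \eqref{eq:proper} and Lemma
\ref{symmetric} give
\begin{equation*}
\log^+ \abs{L(\zeta)} \leq g(\zeta) + O(1) = o(\abs{\zeta}) .
\end{equation*}
By the Phragm\'en--Lindel\"of principle, $L$ is bounded in the right and left
half-planes. It is therefore a constant $\beta$.

For real $\zeta$, the number $w = F(\zeta)$ thus satisfies
$w - \alpha \bar{w} = \beta$. As $\abs{\alpha} = 1$, the solutions of this
equation form a real affine line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planeprop}]
Let $\psi$ be a flat curve. The function $g$ is nonnegative and nonconstant, so
it is not harmonic on $\C$. It is continuous, so $dd^c g$ has no atoms. Hence
there is a point $\zeta_0 \in \supp dd^c g$ with $\psi'(\zeta_0) \neq 0$. Then
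$\zeta_0 \in \R$ and $g(\zeta_0) = 0$. The map $\psi$ sends a small
neighbourhood of $\zeta_0$ onto an embedded disc $\Delta$ on which $G^+$ is not
harmonic.

For each $n \geq 0$, Lemma \ref{lines} applied to $f^n \circ \psi$ gives a
product $\Pi_n$ of two real affine lines such that
\begin{equation*}
f^n \bigl( \psi(\R) \bigr) \subset \Pi_n .
\end{equation*}
Each $\Pi_n$ contains the point $f^n(\psi(\zeta_0))$ of the compact set $K$. So
a subsequence $\Pi_{n_j}$ converges to a product $\ell_1 \times \ell_2$ of real
affine lines.

Let $p$ be a saddle point of period $k$. Passing to a further subsequence,
which does not change the limit, we may assume that $n_j \equiv l \pmod{k}$ for
some $l$. By Lemma \ref{facts}(d), the stable manifold of $f^{-l}(p)$ meets
$\Delta$ at a point $\psi(\zeta)$. This point lies in $K^+$, so $g(\zeta) = 0$,
and $\zeta$ is real by Lemma \ref{symmetric}. Therefore
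$f^{n_j}(\psi(\zeta)) \in \Pi_{n_j}$. These points converge to $p$, and so
$p \in \ell_1 \times \ell_2$.

Thus $\ell_1 \times \ell_2$ contains every saddle periodic point. By Lemma
\ref{facts}(b) it contains $J^*$.
\end{proof}

This completes the proof of Theorem \ref{slicethm}, and of the results in the
introduction.

\section{Example} \label{sec:ex}

Consider the quadratic family
\begin{equation*}
f_{a,c}(x,y) = (y,\, y^2 + c - ax) , \qquad a \neq 0 .
\end{equation*}
It shows that both alternatives in Theorem \ref{mainthm} occur. It also shows
that the theorem becomes false if the $C^1$ hypersurface is replaced by a
rectifiable set, even a rectifiable curve.

\begin{prop}
If $a$ or $c$ is not real, then the measure of maximal entropy of $f_{a,c}$
charges no real hypersurface of class $C^1$. On the other hand, for fixed $a$
and all sufficiently large $\abs{c}$, the set $K$ is contained in a rectifiable
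curve. If in addition $a$ is real and $c < 0$, then $K \subset \R^2$.
\end{prop}

\begin{proof}
Suppose that $\mu$ charges a $C^1$ hypersurface. By Theorem \ref{mainthm},
$f_{a,c}$ preserves a product $\ell_1 \times \ell_2$ of real affine lines. The
first component of the map shows that $\ell_1 = \ell_2$. Write this line as
$w + e\R$ with $e \neq 0$. The second component shows that
\begin{equation*}
(w+te)^2 + c - a(w+se) \in w + e\R \quad \text{for all } s,t \in \R .
\end{equation*}
The coefficients of $t^2$, $t$ and $s$ show that $e$, $w$ and $a$ are real. The
constant term then shows that $c$ is real.

Now fix $a$ and let $\abs{c}$ be large. A point $(y_{-1},y_0) \in K$ determines
a bounded sequence $(y_n)_{n \in \Z}$ with
\begin{equation*}
y_n^2 + c = y_{n+1} + a y_{n-1} .
\end{equation*}
Taking suprema, we get $\sup_n \abs{y_n} = O(\abs{c}^{1/2})$, and then
$y_n = \pm\sqrt{-c} + O(1)$. So every point of $K$ has a well defined sequence
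of signs. If two points have the same sign at time $n$, then
$\abs{y_n + y_n'} \geq \abs{c}^{1/2}$. Subtracting the two recurrences gives
\begin{equation*}
\abs{y_n - y_n'} \leq \theta
\max \bigl( \abs{y_{n-1} - y_{n-1}'} , \abs{y_{n+1} - y_{n+1}'} \bigr) ,
\qquad \theta = \frac{1+\abs{a}}{\abs{c}^{1/2}} .
\end{equation*}
Thus, for each $N$, the signs at the times $\abs{n} \leq N$ divide $K$ into at
most $2^{2N+1}$ pieces of diameter $O(\theta^N)$.

Choose a point in every piece, and join it by a segment to the point chosen in
the piece of the previous generation that contains it. Also join the points of
generation $0$ to each other. If $\theta < 1/4$, the segments have finite total
length and $K$ has length zero. Together with $K$, the segments then form a
continuum of finite length, and such a continuum is a rectifiable curve.

Finally, suppose that $a$ is real and $c < 0$. A point of $K$ and its complex
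conjugate have the same signs at all times, so they coincide.
\end{proof}

\end{document}
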